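\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{An integral semistable comparison theorem}
\author{Claude}
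\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integral form of the $C_{\st}$-conjecture with coefficients. On a proper semistable $p$-adic formal scheme, each \'etale cohomology group of a semistable $\Z_p$-local system, or of a torsion quotient of it, is a quotient of a lattice in a semistable representation with Hodge--Tate weights in the optimal range. The main step is to show that every torsion log prismatic $F$-crystal on $\cO_K$ is a quotient of a free one of the same height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p>0$. Write $G_K$ for its absolute Galois group and $C$ for a completed algebraic closure. Let $X$ be a proper semistable $p$-adic formal scheme over $\cO_K$, and let $\bL$ be a semistable $\Z_p$-local system on $X_K$. Building on work of Tian \cite{Ti}, Du, Moon and Shimizu \cite[Thm.~1.1]{DMS} prove the $C_{\st}$-conjecture with coefficients:
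\begin{equation}\label{eq:Cst}
R\Gamma(X_C,\bL)\otimes_{\Z_p}^L B_{\st}\cong R\Gamma_{\mathrm{HK}}(X_0,\cE_{\mathrm{cris},\mathbf{Q}})\otimes^L_{K_0}B_{\st}.
\end{equation}
Diao, Duan and Yao \cite{DDY} give a second proof. In particular, $H^i(X_C,\bL)[1/p]$ is a semistable representation.

Since $p$ is invertible in $B_{\st}$, the isomorphism \eqref{eq:Cst} says nothing about the torsion in $H^i(X_C,\bL)$ or about $H^i(X_C,\bL/p^n)$. Our aim is to prove semistability integrally, in the same generality. By a \emph{semistable lattice} we mean a $G_K$-stable $\Z_p$-lattice in a semistable representation. Its \emph{weights} are the Hodge--Tate weights, normalized so that $\Z_p(-1)$ has weight $1$.

\begin{thm}[proved in \S\ref{sec:Cst}, based on Theorems~\ref{thm:res-intro} and \ref{thm:height-intro}]\label{thm:main}
Let $X$ be a proper semistable $p$-adic formal scheme over $\cO_K$ of pure relative dimension $d$. Let $\bL$ be a semistable $\Z_p$-local system on $X_K$ with weights in $[h_0,h_1]$. Let $\bT$ be either $\bL$ or the quotient $\bL/\bL'$ by a local subsystem of finite index. Then for $0\le i\le 2d$ there is a $G_K$-equivariant exact sequence
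\[
0\to\Lambda'\to\Lambda\to H^i(X_C,\bT)\to0,
\]
where $\Lambda$ and $\Lambda'$ are semistable lattices with weights in
\[
[\,h_0+\max(0,i-d),\ h_1+\min(i,d)\,].
\]
\end{thm}

There is no condition on $p$, on $i$, on the ramification of $K$ or on the exponent of $\bT$, and $X$ need not be algebraic. The interval cannot be shortened. For an abelian scheme and $\bL=\Z_p(-h_0)\oplus\Z_p(-h_1)$, both endpoints are weights of the lattice $H^i(X_C,\bL)$. By Liu's theorem \cite{Li}, no smaller interval works for all the groups $H^i(X_C,\bL/p^n)$ either.

\begin{rem}
The closest earlier result known to us is due to Emerton and Gee \cite{EG}. For projective $X$ and $\bT=\mathbf{F}_p$, they embed $H^i(X_C,\mathbf{F}_p)$ in the reduction of a semistable lattice with weights in the expected range, after semisimplification when $i>1$. When $ie<p-1$, with $e$ the absolute ramification index, Caruso \cite{Ca} compares torsion \'etale cohomology with log crystalline cohomology.

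Theorem~\ref{thm:main} makes results on quotients of semistable lattices, such as the ramification bounds of Caruso and Liu \cite{CL}, apply to cohomology with coefficients. For constant mod $p$ coefficients and good reduction, \v{C}oupek \cite{Co} obtained ramification bounds directly from prismatic cohomology.
\end{rem}

\begin{rem}
We do not prove two natural refinements. The lattices we construct have nonzero monodromy in general, even if $X$ is smooth and $\bL$ is crystalline. Also, we treat the cohomology groups one at a time and do not represent $R\Gamma(X_C,\bL)$ by a complex of semistable lattices.
\end{rem}

\medskip
\noindent\textbf{Torsion prismatic $F$-crystals.}
Semistable lattices with weights in $[0,h]$ correspond to free $F$-crystals of height $\le h$ on the log prismatic site of $\cO_K$ \cite{DL,DLMS}. Torsion cohomology gives torsion $F$-crystals (Definition~\ref{def:crystal}). The central result of this paper relates the two.

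\begin{thm}[Theorem~\ref{thm:res} and Corollary~\ref{cor:res}]\label{thm:res-intro}
Every torsion $F$-crystal of height $\le h$ is a quotient of a free $F$-crystal of height $\le h$. Hence a finite $\Z_p[G_K]$-module is a quotient of a semistable lattice with weights in $[0,h]$ if and only if it is the \'etale realization of a torsion $F$-crystal of height $\le h$.
\end{thm}

This is an analogue, for all $h$, of Raynaud's embedding of finite flat group schemes in $p$-divisible groups \cite[Thm.~3.1.1]{BBM}. Kisin's argument \cite[Lem.~2.3.4]{Ki} gives a free cover of the underlying Breuil--Kisin module. For $h\ge2$ such a cover usually violates Griffiths transversality, and so carries no action of $G_K$.

We first solve the problem over the log point. We then enlarge the cover by one monodromy string for each generator, modeled on a symmetric power of the Tate curve. The failure of transversality for a generator is used to \emph{define} the top vector of its string, and the rest of the string is obtained by differentiation. No equation is left to solve, and the crystal structure is found by a contracting iteration.

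\medskip
\noindent\textbf{The Frobenius height of the Breuil--Kisin cohomology.}
The second ingredient controls the weights.

\begin{thm}[Proposition~\ref{prop:H}]\label{thm:height-intro}
In Theorem~\ref{thm:main}, suppose that $h_0=0$ and $\bT=\bL/\bL'$. The $i$-th Breuil--Kisin cohomology of $\bT$, modulo $u$-power torsion, is a torsion $F$-crystal of height $\le h_1+\min(i,d)$ with \'etale realization $H^i(X_C,\bT)$.
\end{thm}

For smooth formal schemes, bounds of this type are due to Guo and Li \cite{GL}. We adapt their use of the Nygaard filtration, and rely on the integral prismatic-crystalline comparison of \cite{DMS}.

\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:crystals} describes crystals on $\cO_K$ by one operator. Section~\ref{sec:gauges} treats the log point, and Section~\ref{sec:res} proves Theorem~\ref{thm:res-intro}. The height bound is in Section~\ref{sec:height}, and Section~\ref{sec:Cst} completes the proof of Theorem~\ref{thm:main}.

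\medskip
\noindent\textbf{Notation and conventions.}
Let $W=W(k)$, with Frobenius $\sigma$, and let $\fS=W[\![u]\!]$, with $\phi(u)=u^p$. Let $E\in W[u]$ be the minimal polynomial of a uniformizer of $K$, scaled by a unit so that $E(0)=p$. Unlabeled tensor products are over $\fS$, and $M/u^m$ means $M/u^mM$. For log prismatic sites and semistable local systems we follow \cite{DMS}.

\section{Crystals on the log prismatic site of \texorpdfstring{$\cO_K$}{OK}}\label{sec:crystals}

The Breuil--Kisin log prism $(\fS,(E))$ covers the final object of the log prismatic topos of $\cO_K$. Its self-coproduct is the prismatic envelope
\[
B=\fS[y^{\pm1}]\{w\}^\wedge,\qquad w=(y-1)/E,\qquad \phi(y)=y^p.
\]
The coprojections are the structure map and the map $p_1$ with $p_1(u)=uy$. Both are flat (see \cite{DL} and \cite[Lems.~6.9, 6.10]{DMS}). Let $\epsilon\colon B\to\fS$ be the augmentation.

\begin{defn}\label{def:crystal}
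A \emph{crystal} is a finitely generated $\fS$-module $M$ with a descent datum over $B$, written as a $p_1$-semilinear coaction $\rho\colon M\to B\otimes M$. An \emph{$F$-crystal of height $\le h$} is a crystal $M$ with an injective morphism of crystals $\phi_M\colon\phi^*M\to M$ whose cokernel is killed by $E^h$. It is \emph{free} if $M$ is free over $\fS$. It is \emph{torsion} if $M$ is killed by a power of $p$ and has no $u$-torsion.
\end{defn}

Crystals form an abelian category. A torsion $F$-crystal has no $E$-torsion, because $E$ divides a power of $u$ in $\fS/p^n$. The \emph{\'etale realization}
\[
T(M)=(W(C^\flat)\otimes M)^{\phi=1}
\]
is an exact functor on $F$-crystals, and $\rho$ defines an action of $G_K$ on it. We use the following theorem.

\begin{thm}[{\cite{Ki,DL,DLMS}}]\label{thm:DL}
The functor $T$ is an equivalence from free $F$-crystals of height $\le h$ to semistable lattices with weights in $[0,h]$.
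\end{thm}

\begin{lem}\label{lem:B}\hfill
\begin{enumerate}
\item $B/u$ is the $p$-completed divided power polynomial ring over $W$ in an element $z$ with $y=\exp(pz)$ and $\phi(z)=pz$. The comultiplication sends $z$ to $z\otimes1+1\otimes z$.
\item We have $p_1(f)-f\in uEB$ for $f\in\fS$, and $\phi(\Ker\epsilon)\subset EB$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Among $p$-complete $p$-torsion free $\delta$-algebras over $W$, the ring $B/u$ is universal for an element $y=1+pw$ with $\phi(y)=y^p$. In such an algebra, an element whose Frobenius is divisible by $p$ has all divided powers \cite[Lem.~2.35]{BS}. This applies to $w$, and to any $z$ with $\phi(z)=pz$. So $z=p^{-1}\log y$ and $y=\exp(pz)$ are inverse bijections between the two kinds of elements. The divided power ring is universal for the second kind. Finally, $y$ is group-like.

(2) The first claim follows from $p_1(u)-u=uEw$. For $i\ge1$ we have $\phi^i(E)\phi^i(w)=y^{p^i}-1\in EB$. As $B/E$ is flat over $\cO_K$, this gives $\phi^i(w)\in EB$. Thus the maps $\phi,\phi\epsilon\colon B\to B/E$ agree on $\fS[w,\phi(w),\dots]$. Since $B/E$ is $p$-torsion free, they agree on the $\delta$-subalgebra generated by $w$, which is dense.
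\end{proof}

The module $B$ is topologically free over $\fS$. Choose an $\fS$-linear map
\[
D\colon B\to\fS\quad\text{with}\quad D(1)=0,\qquad D\equiv \frac{d}{dz}\Big|_{z=0}\pmod u.
\]
The convolution algebra $\cD=\Hom_\fS(B,\fS)$ acts on each crystal by $\xi m=(\xi\otimes1)\rho(m)$. A nilpotent endomorphism $\theta$ of a finitely generated $W$-module defines a crystal killed by $u$, with $\rho=\sum_i z^{[i]}\otimes\theta^i$, on which $D$ acts as $\theta$.

\begin{lem}\label{lem:D}
Let $M$ be a crystal, and let $L\subset M$ be the $\fS$-submodule generated by elements $x_a$. If $Dx_a\in L$ for all $a$, then $L$ is a subcrystal. Consequently, an $\fS$-linear map of crystals that commutes with $D$ on a set of generators is a morphism, and a crystal structure is determined by the values of $D$ on generators.
\end{lem}

\begin{proof}
For a finitely generated $\fS$-module $Q$, the map
\[
(D^i\otimes1)_{i\ge0}\colon B\otimes Q\to\prod_{i\ge0}Q
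\]
is injective. For $Q=k$ this follows from Lemma~\ref{lem:B}(1). It extends to modules of finite length by flatness, and to all $Q$ by completeness. Taking $Q=M/L$, we see that $DL\subset L$ implies $\rho(L)\subset B\otimes L$.

In general, put $L'=\cD L$. Lemma~\ref{lem:B}(2) gives $D(fx_a)\in fDx_a+uL'$ for $f\in\fS$, and $D(uL')\subset uL'$. So $L+uL'$ is stable under $D$ and is a subcrystal. Hence it equals $L'$, and $L=L'$ by Nakayama's lemma. For the second assertion, apply the first to the graph of the map. For the third, apply the second to the identity.
\end{proof}

On a Frobenius pullback, the coaction can be divided by $E$. Let $M$ be any crystal. For $f\in\fS$ and $m\in M$ with $\rho(m)=\sum b_i\otimes m_i$, put
\[
\rho'(f\otimes m)=\sum_i\frac{p_1(f)\phi(b_i)-f\phi(\epsilon b_i)}{E}\otimes(1\otimes m_i).
\]
By Lemma~\ref{lem:B}(2), this defines an additive map $\rho'\colon\phi^*M\to(\Ker\epsilon)\otimes\phi^*M$, functorial in $M$. For $x\in\phi^*M$ we have
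\begin{equation}\label{eq:Leibniz}
\rho(x)=1\otimes x+E\rho'(x),\qquad
\rho'(fx)=p_1(f)\rho'(x)+\frac{p_1(f)-f}{E}\otimes x.
\end{equation}
Let $\eta=E/p_1(E)\in1+uB$. For $j\in\Z$, set
\[
\lambda_j=D(\eta^j)\in u\fS,\qquad \partial_jx=(D\otimes1)(\eta^j\rho'(x))\in\phi^*M.
\]

\begin{lem}\label{lem:partial}
The operator $\partial_j$ preserves $u^n\phi^*M$ for all $n$, and
\[
\partial_j(f\otimes m)\equiv f\otimes Dm\pmod u,\qquad
\partial_j(ux)\equiv u(x+\partial_jx)\pmod{u^2}.
\]
If $\phi^*M$ has no $E$-torsion, then in $(\phi^*M)[1/E]$ we have
\begin{equation}\label{eq:star}
D(E^{-j}x)=\lambda_jE^{-j}x+E^{1-j}\partial_jx.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Leibniz}, $\rho'(ux)=u(y\rho'(x)+w\otimes x)$. Modulo $u$ we have $\eta=1$, $E=p$, $\phi(z)=pz$ and $D(w)=1$, and $D(yb)=D(b)$ for $b\in\Ker\epsilon$. The first assertions follow. For \eqref{eq:star}, apply $D\otimes1$ to $\rho(E^{-j}x)=E^{-j}\eta^j(1\otimes x+E\rho'(x))$.
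\end{proof}

\section{Gauges with monodromy}\label{sec:gauges}

We use the gauges of Fontaine and Jannsen \cite{FJ}. Grade $W[s,t]/(st-p)$ by $\deg s=1$ and $\deg t=-1$. For a graded module $G$, let $G^{\infty}$ and $G^{-\infty}$ be the colimits of the $G^j$ along $s$ and along $t$. Write $s^\infty$ and $t^\infty$ for the maps from $G^j$ to them.

\begin{defn}
A \emph{gauge} is a finitely generated graded module $G$ with a $\sigma$-semilinear bijection $\tau\colon G^\infty\to G^{-\infty}$. It has \emph{level $[a,b]$} if $t\colon G^j\to G^{j-1}$ is bijective for $j\le a$ and $s\colon G^j\to G^{j+1}$ is bijective for $j\ge b$. It is \emph{free} if it has a homogeneous basis, and \emph{torsion} if it is killed by a power of $p$. Define $G\{n\}$ by $G\{n\}^j=G^{j+n}$. A \emph{monodromy operator} is a morphism of gauges $N\colon G\{1\}\to G$.
\end{defn}

Gauges of a given level are closed under fiber products. A free gauge has level $[0,b]$ exactly when its basis lies in degrees $0,\dots,b$.

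\begin{lem}[{cf.~\cite[Lem.~2.3.4]{Ki}}]\label{lem:cover}
Every gauge $G$ of level $[0,b]$, with $b\ge0$, is a quotient of a free gauge of level $[0,b]$.
\end{lem}

\begin{proof}
Choose a surjection $P\to G$ from a free graded module with a finite basis in degrees $0,\dots,b$. The free $W$-modules $\sigma^*P^\infty$ and $P^{-\infty}$ have the same rank and both surject onto $G^{-\infty}$. Since $W$ is local, they are isomorphic over $G^{-\infty}$. This defines $\tau$ on $P$.
\end{proof}

\begin{lem}\label{lem:factor}
Let $f\colon Y\to G$ be a morphism of torsion gauges of levels $[-1,b]$ and $[0,h]$. If $b=-1$, then $f=0$. If $b\ge0$, then $f$ factors through a torsion gauge of level $[0,b]$.
\end{lem}

\begin{proof}
Use $t$ to identify $G^j$, for $j\le0$, with $G^{-\infty}$. Choose $n$ with $p^nG=0$.

Suppose $b=-1$. The map $\tau s^\infty$ gives a bijection $F_Y$ of $Y^{-1}=Y^{-\infty}$ and an endomorphism $F$ of $G^0$. Since $st=p$, we have $fF_Y=pFf$ on $Y^{-1}$. Thus $f=p^nF^nfF_Y^{-n}=0$ on $Y^{-1}$, which generates $Y$.

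Suppose $b\ge0$. Let $\Phi=\tau s^\infty\colon G^b\to G^0$, and let
\[
\Omega=\{g=(g_m)_{m\ge0}: g_m\in G^b,\ \Phi(g_{m+1})=t^bg_m\},
\]
where $c\in W$ acts on $g_m$ through $\sigma^{-m}(c)$. Let $S$ be the shift $(g_m)\mapsto(g_{m+1})$. Put $v=\tau^{-1}t^\infty$ on $Y^b=Y^\infty$. The formula $\iota(x)=(fv^mx)_m$ defines a $W$-linear map $\iota\colon Y^b\to\Omega$ with $S\iota=\iota v$. Set
\[
\Omega'=\{g\in\Omega: S^mg\in\iota(Y^b)+p^m\Omega\ \text{ for all }m\ge0\}.
\]
This submodule contains $\iota(Y^b)$, is stable under $S$, and contains every $g\in\Omega$ with $Sg\in p\Omega'$. It has finite length, because $S^n\Omega'\subset\iota(Y^b)$ and $\Ker S^n$ has finite length.

For $0\le j\le b$ put
\[
\widetilde H^j=\{(\gamma,g)\in G^j\times\Omega': t^j\gamma=\Phi(g_0)\},\qquad c(\gamma,g)=(c\gamma,\sigma^{-1}(c)g).
\]
Let $H^j=\widetilde H^j$ for $j<b$, and let $H^b=\Omega'$, embedded in $\widetilde H^b$ by $g\mapsto(g_0,Sg)$. If $b=0$, then $S$ is injective, hence bijective on $\Omega'$. So $H^0=\widetilde H^0$ in all cases. Define
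\[
t(\gamma,g)=(t\gamma,g),\qquad s(\gamma,g)=(s\gamma,pg),\qquad \tau(g)=(\Phi(g_0),g).
\]
The third property of $\Omega'$ shows $sH^{b-1}\subset H^b$ when $b\ge1$, and $\tau\colon H^b\to H^0$ is a $\sigma$-semilinear bijection. These data extend uniquely to a torsion gauge $H$ of level $[0,b]$. The maps $x\mapsto(fx,\iota\tau^{-1}t^\infty x)$ and $(\gamma,g)\mapsto\gamma$, in degrees $\le b$, commute with $s$, $t$ and $\tau$. They give morphisms $Y\to H\to G$ with composite $f$.
\end{proof}

\begin{prop}\label{prop:gauge}
Let $G$ be a torsion gauge of level $[0,h]$ with a monodromy operator. There are a free gauge $P$ of level $[0,h]$ with a nilpotent monodromy operator and a surjection $P\to G$ compatible with these operators.
\end{prop}

\begin{proof}
Put $G_h=G$, $\beta_h=\mathrm{id}$ and $G_{-1}=0$. By descending induction on $j$, Lemma~\ref{lem:factor} gives torsion gauges $G_j$ of level $[0,j]$ and morphisms $\beta_j\colon G_j\to G$ and $\nu_j\colon G_j\{1\}\to G_{j-1}$ with $N\beta_j=\beta_{j-1}\nu_j$. Put $P_{-1}=0$. By ascending induction, Lemma~\ref{lem:cover} gives free gauges $P_j$ of level $[0,j]$ and surjections
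\[
P_j\twoheadrightarrow G_j\times_{G_{j-1}\{-1\}}P_{j-1}\{-1\}\twoheadrightarrow G_j.
\]
Take $P=\bigoplus_jP_j$, with $N$ the sum of the maps $P_j\{1\}\to P_{j-1}$, and map it to $G$ through the $\beta_j$.
\end{proof}

\section{Resolutions of torsion prismatic \texorpdfstring{$F$}{F}-crystals}\label{sec:res}

Let $M$ be a torsion $F$-crystal of height $\le h$. Regard $V=\phi^*M$ as a subcrystal of $M$, and put
\[
F^j=V\cap E^jM,\qquad G^j=F^j/uF^j\qquad(j\in\Z).
\]
Then $F^j=V$ for $j\le0$ and $F^j=E^jM$ for $j\ge h$. Let $t$ be induced by inclusion and $s$ by multiplication by $E$. We have $G^\infty=M/u$ via $E^jm\mapsto m$, and $G^{-\infty}=V/u$. With $\tau(m)=1\otimes m$, we obtain a torsion gauge $G$ of level $[0,h]$.

\begin{lem}\label{lem:N}
Each $\partial_i$ maps $F^j$ into $F^{j-1}$. All the $\partial_i$ induce the same monodromy operator $N$ on $G$, and $N$ acts on $G^\infty=M/u$ as $D$.
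\end{lem}

\begin{proof}
For $x\in F^j$ we have $E\rho'(x)=\rho(x)-1\otimes x\in B\otimes E^jM$. By flatness, $\rho'(x)\in B\otimes F^{j-1}$. Now \eqref{eq:Leibniz} and Lemma~\ref{lem:B}(2) show that $\partial_i$ induces $W$-linear maps $G^j\to G^{j-1}$ that commute with $s$ and $t$. They do not depend on $i$, as $\eta\equiv1$ modulo $u$. On $G^\infty$ we obtain $D$ by \eqref{eq:star}, and on $G^{-\infty}$ we obtain $1\otimes D$ by Lemma~\ref{lem:partial}. So $N$ commutes with $\tau$.
\end{proof}

\begin{thm}\label{thm:res}
There is an exact sequence $0\to\fP_1\to\fP\to M\to0$ of $F$-crystals in which $\fP$ and $\fP_1$ are free of height $\le h$.
\end{thm}

\begin{proof}
It suffices to construct the surjection. Its kernel is free because $M$ has no $u$-torsion, and has height $\le h$ by the snake lemma.

\smallskip\noindent\emph{Step 1: generators of $M$.}
Take $P\to G$ as in Proposition~\ref{prop:gauge}, and a basis $\bar e_a\in P^{w_a}$ $(a\in I)$, where $0\le w_a\le h$. Lift the image of $\bar e_a$ to $x_a\in F^{w_a}$. By Nakayama's lemma, $F^j$ is generated by the elements $E^{\max(0,j-w_b)}x_b$. In particular, the elements $m_a=E^{-w_a}x_a$ generate $M$.

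Expand $N\bar e_a$ in the basis, lift the coefficients, and correct by an element of $uF^{w_a-1}$. This gives
\begin{equation}\label{eq:nab}
\partial_{w_a}x_a=\sum_bn_{ab}x_b,\qquad n_{ab}\in E^{\max(0,w_a-1-w_b)}\fS,
\end{equation}
where $(n_{ab}(0))$ is the matrix of $N$ on $P^{-\infty}$ in the basis $t^\infty\bar e_a$. Put $n'_{ab}=E^{1+w_b-w_a}n_{ab}\in\fS$. Then $(n'_{ab}(0))$ is the matrix of $N$ on $P^\infty$ in the basis $s^\infty\bar e_a$. By \eqref{eq:star},
\begin{equation}\label{eq:Dm}
Dm_a=\lambda_{w_a}m_a+\sum_bn'_{ab}m_b.
\end{equation}

\smallskip\noindent\emph{Step 2: the module $\fP$.}
Let $\fP=\fP'\oplus\fP''$, where $\fP'$ is free on symbols $\ell_a$ and $\fP''$ is free on symbols $\ell_{a,i}$ for $a\in I$ and $0\le i<w_a$. Set $\ell_{a,-1}=0$. Define a surjection $q\colon\fP\to M$ by $q(\ell_a)=m_a$ and $q(\fP'')=0$.

Identify $\fP'/u$ with $P^\infty$ by $\ell_a\mapsto s^\infty\bar e_a$. Let $\theta$ be the nilpotent endomorphism of $\fP/u$ that equals $N$ on $\fP'/u$ and sends $\ell_{a,i}$ to $\ell_{a,i-1}$. It makes $\fP/u$ a crystal, and $\fP/u\to M/u$ is a morphism. By a \emph{structure modulo $u^m$} we mean a crystal structure on $\fP/u^m$ that lifts this one and makes $q\colon\fP/u^m\to M/u^m$ a morphism.

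Let $\cK$ be the kernel of $\phi^*q\colon\phi^*\fP\to V$. As $V$ has no $u$-torsion, $\cK/u^m$ is the kernel of $\phi^*\fP/u^m\to V/u^m$. Use $\tau$ to identify $\phi^*\fP'/u$ with $P^{-\infty}$. Since $\phi^*\fP'\to V$ is onto, we can choose
\[
e_a\in\phi^*\fP\quad\text{with}\quad e_a\equiv t^\infty\bar e_a\pmod u,\qquad \phi^*q(e_a)=x_a.
\]

\smallskip\noindent\emph{Step 3: the error terms.}
A structure modulo $u^m$ makes $\phi^*\fP/u^{pm}$ a crystal, with operators $\partial_j$ that preserve $\cK/u^{pm}$. Put
\[
r_a=\partial_{w_a}e_a-\sum_bn_{ab}e_b\ \in\ \phi^*\fP/u^{pm}.
\]
This element lies in $\cK/u^{pm}$ by \eqref{eq:nab}, and it vanishes modulo $u$ by Lemma~\ref{lem:partial}. As $p\ge2$, its class modulo $u^2$ depends only on $\theta$ and the $e_b$.

Replace each $e_a$ by $e_a+u\kappa_a$ with $\kappa_a\in\cK$. By Lemma~\ref{lem:partial}, the class of $r_a/u$ in $\cK/u$ changes by
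\[
\kappa_a+(1\otimes\theta)\kappa_a-\sum_bn_{ab}(0)\kappa_b.
\]
This endomorphism of $(\cK/u)^I$ is the identity plus a difference of commuting nilpotent maps, so it is bijective. We may therefore fix the $e_a$, once and for all, so that for every structure
\begin{equation}\label{eq:r}
r_a\equiv u\otimes\ell_{a,w_a-1}\pmod{u^2}.
\end{equation}

\smallskip\noindent\emph{Step 4: constructing a new structure.}
Suppose given a structure modulo $u^m$, an integer $2\le m'\le pm$, and, for each $a$ with $w_a\ge1$, an element $f_{a,w_a-1}\in\cK/u^{m'}$ with
\begin{equation}\label{eq:f}
uf_{a,w_a-1}\equiv r_a\pmod{u^{m'}},\qquad f_{a,w_a-1}\equiv1\otimes\ell_{a,w_a-1}\pmod u.
\end{equation}
In $U=\phi^*\fP/u^{m'}$, define $f_{a,i-1}=\partial_if_{a,i}$ for $1\le i<w_a$. Then $f_{a,i}\in\cK/u^{m'}$ and $f_{a,i}\equiv1\otimes\ell_{a,i}$ modulo $u$. So the $e_a$ and the $f_{a,i}$ form a basis of $U$ over $\fS/u^{m'}$. Note that $E$ is a nonzerodivisor in this ring.

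Let $L\subset E^{-h}U$ be the span of the elements $E^{-w_a}e_a$ and $E^{-i}f_{a,i}$. It contains $U$. Identify $L$ with $\fP/u^{m'}$ by calling these elements $\ell_a$ and $\ell_{a,i}$. By \eqref{eq:star},
\begin{equation}\label{eq:Dl}
\begin{aligned}
D\ell_a&=\lambda_{w_a}\ell_a+\textstyle\sum_bn'_{ab}\ell_b+E^{1-w_a}r_a,\\
D\ell_{a,i}&=\lambda_i\ell_{a,i}+\ell_{a,i-1}\qquad(i\ge1),\\
D\ell_{a,0}&=E\,\partial_0f_{a,0}.
\end{aligned}
\end{equation}
If $w_a\ge1$, then $E^{1-w_a}r_a=u\ell_{a,w_a-1}$. If $w_a=0$, then $E^{1-w_a}r_a$ lies in the image of $u^2\cK$ in $U$, by \eqref{eq:r}. The element $\partial_0f_{a,0}$ lies in the image of $u\cK$.

Thus all the right-hand sides lie in $L$, and $L$ is a subcrystal by Lemma~\ref{lem:D}. Modulo $u$, the formulas say that $D=\theta$. On $U\subset L$ the map $q$ agrees with $\phi_M\circ\phi^*q$, as one sees on the basis, so it kills the image of $\cK$. Comparing \eqref{eq:Dl} with \eqref{eq:Dm}, we find that $q$ commutes with $D$ on the basis of $L$. By Lemma~\ref{lem:D}, we have obtained a structure modulo $u^{m'}$.

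For $m\ge2$, we can take $m'=pm-1$ and $f_{a,w_a-1}=r_a/u$. This attaches to a structure $\varepsilon$ modulo $u^m$ a structure $\Theta(\varepsilon)$ modulo $u^{pm-1}$. The operation $\Theta$ commutes with reduction to a smaller $m$.

\smallskip\noindent\emph{Step 5: a fixed point modulo $u^2$.}
Let $\Sigma$ be the set of structures modulo $u^2$ such that, for all $a$,
\[
D\ell_a=\lambda_{w_a}\ell_a+\sum_bn'_{ab}\ell_b+u\ell_{a,w_a-1}.
\]
Every structure produced in Step 4 reduces to an element of $\Sigma$. The set $\Sigma$ is nonempty: by \eqref{eq:r}, Step 4 applies with $m=1$, $m'=2$ and $f_{a,w_a-1}=1\otimes\ell_{a,w_a-1}$.

We claim that $\Theta(\varepsilon)$ modulo $u^2$ is independent of $\varepsilon\in\Sigma$. The subcrystal $(\fP'+u\fP)/u^2\fP$ is generated by the $\ell_a$ and the $u\ell_{a,i}$, on which $D$ does not depend on $\varepsilon$. By Lemma~\ref{lem:D}, neither does $\rho(\ell_a)$. Hence the values of $\partial_j$ on $\phi^*\fP'$ are independent of $\varepsilon$ modulo $u^{2p}$. By \eqref{eq:Leibniz}, its values on $u\phi^*\fP$ modulo $u^{p+1}$ depend only on $\theta$. Since $e_a\in\phi^*\fP'+u\phi^*\fP$, the class of $r_a$ modulo $u^3$ is independent of $\varepsilon$. So is $f_{a,w_a-1}$ modulo $u^2$, and so is the crystal $\phi^*\fP/u^2$ with its operators $\partial_j$. This proves the claim.

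Let $\varepsilon_1\in\Sigma$ be the common value. Then $\Theta(\varepsilon_1)$ lifts $\varepsilon_1$.

\smallskip\noindent\emph{Step 6: passage to the limit.}
Put $\varepsilon_{n+1}=\Theta(\varepsilon_n)$. By induction $\varepsilon_{n+1}$ lifts $\varepsilon_n$. As $pm-1>m$ for $m\ge2$, these structures converge to a crystal structure on $\fP$ for which $q$ is a morphism. The $f_{a,i}$ converge in $\cK$. Define
\[
\phi_\fP\colon\phi^*\fP\to\fP,\qquad e_a\mapsto E^{w_a}\ell_a,\quad f_{a,i}\mapsto E^i\ell_{a,i}.
\]
At each finite stage this is the inclusion $U\subset L$ of Step 4. So it is a morphism of crystals and $q\phi_\fP=\phi_M\circ\phi^*q$. It is injective, and its cokernel is killed by $E^h$.
\end{proof}

\begin{cor}\label{cor:res}
A finite $\Z_p[G_K]$-module is a quotient of a semistable lattice with weights in $[0,h]$ if and only if it is isomorphic to $T(M)$ for a torsion $F$-crystal $M$ of height $\le h$.
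\end{cor}

\begin{proof}
Given $M$, apply $T$ to the sequence in Theorem~\ref{thm:res} and use Theorem~\ref{thm:DL}. Conversely, an inclusion $\Lambda'\subset\Lambda$ of finite index comes from an injection of free $F$-crystals whose cokernel $M$ is killed by a power of $p$. As $M$ has projective dimension at most $1$, it has no $u$-torsion. So it is a torsion $F$-crystal of height $\le h$, and $T(M)=\Lambda/\Lambda'$.
\end{proof}

\section{The Frobenius height of the Breuil--Kisin cohomology}\label{sec:height}

\begin{setup}\label{setup}
Let $X$ be as in Theorem~\ref{thm:main}. Let $\bL'\subset\bL$ be an inclusion of finite index of semistable local systems with weights in $[0,h]$. Let $\cE'\to\cE$ be the corresponding map of completed prismatic $F$-crystals; $\cE$ is the object obtained by applying $j_*$ in \cite[Prop.~6.15, Thm.~7.8]{DMS}.

Choose a finite \'etale cover of $X$ by small affines. Let $R^\bullet$ be the \v{C}ech nerve, relative to $\fS$, of their Breuil--Kisin log prisms \cite[Const.~6.14]{DMS}. The ring $R^0$ is regular, its Frobenius is flat, and the maps $R^0\to R^n$ are flat. The module $\cE(R^0)$ consists of the sections of a vector bundle on the complement of $V(p,E)$, so it is reflexive. We have $\cE(R^n)=R^n\otimes_{R^0}\cE(R^0)$. The complex $\cE(R^\bullet)$ computes the Breuil--Kisin cohomology of $\cE$, which is perfect over $\fS$ \cite[Thm.~6.19, Prop.~6.20]{DMS}. Put
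\[
M^\bullet=\cE(R^\bullet)/\cE'(R^\bullet).
\]
This complex is killed by a power of $p$. We call its cohomology the \emph{Breuil--Kisin cohomology} of $\bL/\bL'$.
\end{setup}

\begin{lem}\label{lem:effective}
We have $E^h\cE(R^0)\subset\phi^*\cE(R^0)\subset\cE(R^0)$, and likewise for $\cE'$. The module $M^0$ has no $E$-torsion.
\end{lem}

\begin{proof}
By reflexivity, it suffices to show that $\phi_\cE$ and $E^h\phi_\cE^{-1}$ have no pole along $E=0$. This can be checked after inverting $p$, where the modules are projective. The leading term of a pole would be a nonzero map of vector bundles over the reduced affinoid algebra $(R^0/E)[1/p]$. It would then be nonzero at a classical point $x$. Lift $x$ to a map of log prisms $R^0\to\Ainf$. After inverting $p$, the pullback of $\cE(R^0)$ is the base change of the $F$-crystal attached to the stalk $\bL_x$. That has height $\le h$ by Theorem~\ref{thm:DL}, a contradiction.

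Since $\cE'(R^0)$ is reflexive and $\cE(R^0)$ is torsion free, the associated primes of $M^0$ have height one. They contain $p$, so they do not contain $E$.
\end{proof}

\begin{prop}\label{prop:height}
Let $j=\min(i,d)$. The cokernel of the Frobenius map $\phi^*H^i(M^\bullet)\to H^i(M^\bullet)$ is killed by $E^{h+j}$.
\end{prop}

\begin{proof}
Let $\operatorname{Spf}S^\bullet$ be the \v{C}ech nerve of the chosen cover of $X$. Embed $\operatorname{Spf}S^n$ in the $(n+1)$-fold product of $\operatorname{Spf}R^0$ over $\fS$, exactify, and complete along $\operatorname{Spf}S^n$. This gives a cosimplicial $\delta$-ring $Q^\bullet$ with $Q^0=R^0$. Each $Q^n$ is a power series ring over a completely \'etale $R^0$-algebra, and its Frobenius is finite flat. The kernel of $Q^n\to S^n$ is generated by $E$ and the variables, and $R^n$ is its prismatic envelope \cite[\S3]{Ko}. Put
\[
\widetilde R^\bullet=Q^\bullet\otimes_{\phi,Q^\bullet}R^\bullet,\qquad
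\widetilde M^\bullet=Q^\bullet\otimes_{\phi,Q^\bullet}M^\bullet.
\]
Each $\widetilde R^n$ is flat over $Q^0$ by \cite[Prop.~3.13]{BS}. The Frobenius of $M^\bullet$ factors as
\[
\fS\otimes_{\phi,\fS}M^\bullet\xrightarrow{\ \alpha\ }\widetilde M^\bullet\xrightarrow{\ \beta\ }R^\bullet\otimes_{\phi,R^\bullet}M^\bullet\xrightarrow{\ \gamma\ }M^\bullet.
\]
By Lemma~\ref{lem:effective}, multiplication by $E^h$ on the complex $M^\bullet$ factors through $\gamma$. It remains to show that $\alpha$ is a quasi-isomorphism and that $E^j$ kills the cokernel of $H^i(\beta)$.

\smallskip\noindent\emph{The map $\alpha$.}
We may replace $M^\bullet$ by $\cE(R^\bullet)$ or $\cE'(R^\bullet)$. All terms are then $u$-torsion free and $u$-complete, so we may work modulo $u$. By \cite[Cor.~2.39]{BS}, $\widetilde R^\bullet/u$ is the $p$-completed PD-envelope of $Q^\bullet/u\to S^\bullet\otimes_{\cO_K}k$. It is the \v{C}ech nerve of a cover in the log crystalline site of the special fiber over $W$, and also in the $\delta_{\log}$-crystalline site. The map $\alpha$ modulo $u$ is induced by regarding these $\delta_{\log}$-PD thickenings as prisms over the Frobenius twist of the special fiber. So it is the integral prismatic-crystalline comparison map over $W$, which is a quasi-isomorphism by \cite[Thms.~5.5, 6.25]{DMS}.

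\smallskip\noindent\emph{The map $\beta$.}
The ring $R^n$ is the derived prismatic cohomology of $S^n$ over the prism $(Q^n,(E))$ \cite[Ex.~7.9]{BS}. Let $\mathcal N^m\subset\widetilde R^\bullet$ be the Nygaard filtration, that is, the preimage of $E^mR^\bullet$ under the relative Frobenius $\phi_{\mathrm{rel}}\colon\widetilde R^\bullet\to R^\bullet$. We use two facts from \cite[\S\S5.1, 5.2]{BL}, together with the identification of derived de Rham cohomology with PD-envelopes \cite[Cor.~3.40]{Bh}.
\begin{enumerate}
\item[(a)] $\widetilde R^\bullet/E$ is the $p$-completed PD-envelope of $Q^\bullet/E\to S^\bullet$, and $\mathcal N^m/E\mathcal N^{m-1}$ is the $m$-th step $J^{[m]}$ of its PD-filtration.
\item[(b)] $E^{-m}\phi_{\mathrm{rel}}$ identifies $\mathcal N^m/\mathcal N^{m+1}$ with the $m$-th step of the conjugate filtration of $R^\bullet/E$, which is exhaustive modulo $p$.
\end{enumerate}
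By (b), the maps $E^{-m}\phi_{\mathrm{rel}}$ identify $R^\bullet$ with the derived $(p,E)$-completion of the colimit of $\mathcal N^0\xrightarrow{E}\mathcal N^1\xrightarrow{E}\cdots$.

Let $C_m$ be the complex $\mathcal N^m\otimes_{\widetilde R^\bullet}\widetilde M^\bullet$. Termwise it is $\mathcal N^m\otimes_{R^0}\phi^*M^0$. The module $\phi^*M^0$ is perfect over $R^0$, has no $E$-torsion, and is killed by a power of $p$, while $J^{[m]}$ is termwise flat over $R^0/E$. So these tensor products agree with the derived ones, each $C_m$ is derived $E$-complete, and $E\colon C_{m-1}\to C_m$ is injective. The target of $\beta$ is the derived $E$-completion of $C_\infty=\varinjlim C_m$.

The cosimplicial module $\widetilde M^\bullet/E$ is cartesian over $\widetilde R^\bullet/E$. It therefore defines a log crystal, and so a coherent sheaf $\mathcal V$ on $X$ with log connection. By (a) and the filtered Poincar\'e lemma (\cite[Thm.~7.2]{BO}; see \cite[\S1.8]{Be} for log schemes),
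\[
C_m/C_{m-1}\simeq R\Gamma(X,\mathcal V\otimes_{\cO_X}\omega^{\ge m}_{X/\cO_K}).
\]
This complex has no cohomology in degrees $<m$, and it is acyclic if $m>d$.

Hence $Z=C_\infty/C_j$ is acyclic if $j=d$. In any case $H^n(Z)=0$ for $n\le j$, and $H^{j+1}(Z)=H^{j+1}(C_{j+1}/C_j)$ is killed by $E$. The $E$-adic Tate module of the latter group is zero, so the derived $E$-completion of $Z$ has no cohomology in degrees $\le j$. It follows that
\[
H^i(C_j)\to H^i(R^\bullet\otimes_{\phi,R^\bullet}M^\bullet)
\]
is surjective. The product of this map with $E^j$ is the composite of $H^i(C_j)\to H^i(\widetilde M^\bullet)$ with $H^i(\beta)$. So $E^j$ kills the cokernel of $H^i(\beta)$.
\end{proof}

\section{Application to the \texorpdfstring{$C_{\st}$}{Cst}-conjecture}\label{sec:Cst}

\begin{prop}\label{prop:H}
In Set-up~\ref{setup}, let $\fH$ be the quotient of $H^i(M^\bullet)$ by its $u$-power torsion. Then $\fH$ is a torsion $F$-crystal of height $\le h+\min(i,d)$, and $T(\fH)\cong H^i(X_C,\bL/\bL')$ as $G_K$-modules.
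\end{prop}

\begin{proof}
The module $H^i(M^\bullet)$ is finitely generated, by perfectness. The relative prismatic cohomology of the cone of $\cE'\to\cE$ is functorial in the base log prism. It commutes with flat base change from $\fS$, by \cite[Prop.~6.20, Thm.~6.21]{DMS} and their proofs. Applying this to the self-coproducts of $\fS$ makes $H^i(M^\bullet)$ a crystal, compatibly with Frobenius. Applying it to $\Ainf$ identifies $\Ainf\otimes H^i(M^\bullet)$, $G_K$-equivariantly, with the cohomology of the cone over $\Ainf$.

Since $p_1(u)B=uB$, the $u$-power torsion is a subcrystal, so $\fH$ is a crystal. By Proposition~\ref{prop:height}, the cokernel of $\phi^*\fH\to\fH$ is killed by $E^{h+\min(i,d)}$. After inverting $u$, this map is a surjection between modules of the same finite length. So it is injective.

Tian's theorem (\cite{Ti}; see \cite[Thm.~7.10]{DMS}) gives an isomorphism
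\[
R\Gamma_{\Ainf}(X,\cE)[1/\mu]\cong R\Gamma(X_C,\bL)\otimes^L_{\Z_p}\Ainf[1/\mu]
\]
compatible with $\phi$ and $G_K$, where $\mu=[(1,\zeta_p,\zeta_{p^2},\dots)]-1$. It is induced by maps of sheaves that are functorial in $\cE$ \cite[\S7.3]{DMS}, so it passes to the cone of $\cE'\to\cE$. As $(\Ainf/p^n)[1/\mu]=W_n(C^\flat)$, we get
\[
W(C^\flat)\otimes\fH\cong W(C^\flat)\otimes_{\Z_p}H^i(X_C,\bL/\bL').
\]
Taking Frobenius invariants finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Any $G_K$-stable submodule of a semistable lattice is a semistable lattice with weights in the same interval. So it suffices to find $\Lambda$. For the same reason, the quotients of semistable lattices with weights in a given interval are closed under submodules and finite direct sums.

Suppose first that $\bT=\bL/\bL'$ and $i\le d$. After a Tate twist we may assume $h_0=0$. Proposition~\ref{prop:H} and Corollary~\ref{cor:res} then give $\Lambda$ with weights in $[0,h_1+i]$.

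Next let $\bT=\bL/\bL'$ and $i>d$. The Pontryagin dual of $\bT$ is $\bT^\vee=\bL'^\vee/\bL^\vee$. By the first case, $H^{2d-i}(X_C,\bT^\vee)(d)=\Lambda_1/\Lambda_2$ for semistable lattices with weights in $[-h_1-d,\,-h_0+d-i]$. By Poincar\'e duality for smooth proper rigid spaces \cite{LRZ}, this finite module is dual to $H^i(X_C,\bT)$. So $H^i(X_C,\bT)=\Lambda_2^\vee/\Lambda_1^\vee$, and these lattices have weights in $[h_0+i-d,\,h_1+d]$.

Finally let $\bT=\bL$, and put $H=H^i(X_C,\bL)$. By \cite[Thm.~1.1]{DMS}, $H/H_{\mathrm{tors}}$ is a semistable lattice. Its weights are the jumps of the Hodge filtration on $H^i_{\mathrm{dR}}(X_K,D_{\mathrm{dR}}(\bL))$. A jump at $n$ requires $H^{i-m}(X_K,\mathrm{gr}^{n-m}D_{\mathrm{dR}}(\bL)\otimes_{\cO}\Omega^m)\neq0$ for some $m$. Then $h_0\le n-m\le h_1$ and $\max(0,i-d)\le m\le\min(i,d)$, so $n$ lies in the stated interval. If $p^r$ kills $H_{\mathrm{tors}}$, the map
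\[
H\to H/H_{\mathrm{tors}}\oplus H^i(X_C,\bL/p^r)
\]
is injective. The result now follows from the torsion case.
\end{proof}

\end{document}
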